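\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hh}{\mathsf h}
\newcommand{\low}{\mathsf{low}}
\newcommand{\up}{\mathsf{up}}
\newcommand{\cell}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title[A two-color Yang-Baxter field]{A two-color Yang-Baxter field and exact sampling of the domain wall six vertex model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a random field of two-color particle configurations whose color count is the height function of the antiferroelectric six vertex model with domain wall boundary conditions. The field starts from a determinantal point process. It is grown by bijectivising a skew Cauchy identity for LLT weights on the whole line, whose coefficients are the six vertex weights. This gives an exact sampling algorithm on the $N\times N$ square with expected running time $O(N^3)$ for every $\Delta<-1$, and a probabilistic proof of the Izergin-Korepin formula. We also give exact polynomial time samplers for $\Delta=-1$ and for $\Delta>1$.
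\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Domino shuffling \cite{EKLP}, \cite{Pro} draws an exact sample of the six vertex model with domain wall boundary conditions in $O(N^3)$ operations, provided that the weights are free fermionic. For other weights the partition function is still a determinant \cite{Kor}, \cite{Ize}. The random configuration, however, is not known to be determinantal, and it is simulated by Markov chains.

Bufetov and Petrov \cite{BP} turned the Yang-Baxter equation into a Markov transition, a procedure they named \emph{bijectivisation}. They used it to grow an array of random partitions, the \emph{Yang-Baxter field}; see \cite{Pet} for a survey of later work. One column of their field is a six vertex model with stochastic weights and free outgoing boundary, which is easy to sample directly. They expected the idea to be useful for other Yang-Baxter equations. Here we build a field for a six vertex model which is not stochastic and whose entire boundary is fixed. Our main results are:
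\begin{itemize}
\item The antiferroelectric six vertex weights are the coefficients of a skew Cauchy identity for two-color LLT weights on $\Z$ (Theorem~\ref{thm:cauchy}).
\item Bijectivisation of this identity gives a field which couples the domain wall model exactly to a determinantal process (Theorem~\ref{thm:field}). The Izergin-Korepin formula says that total mass is conserved as the field grows (Corollary~\ref{cor:IK}).
\item The field is an exact sampling algorithm for the whole antiferroelectric phase, with the same order of running time as domino shuffling (Theorem~\ref{thm:main}).
\end{itemize}

\subsection{Exact sampling}
A \emph{domain wall height function} is a map $h\colon\{0,\dots,N\}^2\to\Z$ which increases by $0$ or $1$ with each unit step to the right or up, and satisfies
\begin{equation}\label{eq:DW}
h(i,0)=h(0,j)=0,\qquad h(N,j)=j,\qquad h(i,N)=i.
\end{equation}
The \emph{cell} $(i,j)$ is the unit square with northeast corner $(i,j)$. Given $a,b,c>0$, a cell with the displayed heights at its corners has weight
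\begin{equation}\label{eq:w}
w\cell{NW}{NE}{SW}{SE}=
\begin{cases}
a,& NE-SW\in\{0,2\},\\
b,& NW\ne SE,\\
c,& NE-SW=1\text{ and }NW=SE.
\end{cases}
\end{equation}
We set $w=0$ if one of the four increments is not $0$ or $1$. Let $\mathbb P_N(h)$ be the product of all cell weights divided by the partition function $Z_N$, and put $\Delta=(a^2+b^2-c^2)/(2ab)$. Such functions $h$ are the corner sum matrices of alternating sign matrices. For $a=b=1$, the measure gives weight $c^2$ to each entry $-1$.

By an \emph{operation} we mean an arithmetic operation, square root or comparison of real numbers, or drawing a uniform number from $[0,1]$.

\begin{theorem}\label{thm:main}
Fix $a,b,c>0$ with $\Delta\le-1$ or $\Delta>1$. There is a randomized algorithm whose output has distribution exactly $\mathbb P_N$. Its expected number of operations is $O(N^3)$ if $|\Delta|>1$, and $O(N^5)$ if $\Delta=-1$.
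\end{theorem}

The main case is the antiferroelectric phase $\Delta<-1$. There a typical configuration has frozen, liquid and antiferroelectric regions side by side; see \cite{AR} for simulations and \cite{Buf} for the recently announced limit shape. Theorem~\ref{thm:main} does not cover $-1<\Delta\le1$, which includes uniform alternating sign matrices. Remark~\ref{rmk:gap} explains why.

\subsection{Markov chain methods}
For $a=b=c$, Luby, Randall and Sinclair \cite{LRS} proved a polynomial mixing bound, and coupling from the past \cite{PW} gives exact samples. Approximation algorithms on four-regular graphs were found by Cai, Liu and Lu \cite{CLL} in part of the disordered phase. Chen and Liu recently covered all weights each of which is at most the sum of the other two (we know this result from \cite[Section 2.5]{PR}).

The known results in the ordered phases $|\Delta|>1$ are negative. Approximation is NP-hard on general graphs \cite{CLL}. Local dynamics on the square lattice mixes exponentially slowly for ranges of weights, with boundary conditions other than ours \cite{Liu}, \cite{FR}. With domain walls, trapping of the chain in the antiferroelectric phase is pointed out in \cite{LKV}. To our knowledge no polynomial time sampler for $\mathbb P_N$, exact or approximate, was known for $\Delta<-1$.

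\subsection{The two-color field}
For $\Delta<-1$ we may rescale the weights so that
\begin{equation}\label{eq:param}
a=\sinh(\eta-u),\qquad b=\sinh u,\qquad c=\sinh\eta,\qquad 0<u<\eta .
\end{equation}
Write $p^-=\max(-p,0)$, and consider the probability measure on $N$-point subsets of $2\Z$
\begin{equation}\label{eq:ensemble}
\mathrm{Prob}(\{p_1,\dots,p_N\})\ \propto\ \prod_{i<j}(p_i-p_j)^2\prod_{i=1}^N\mu(p_i),
\qquad \mu(p)=e^{-up-\eta p^-}.
\end{equation}
Zinn-Justin \cite{ZJ} derived from the Izergin-Korepin formula that $Z_N$ is, up to a simple factor, the normalizing constant of \eqref{eq:ensemble}. This is the starting point of the asymptotic analysis in \cite{BL}. We put the two random objects on one probability space.

\begin{theorem}\label{thm:intro}
Let $\Delta<-1$. There are random sets $S^{(i,j)}\subset\Z$, $0\le i,j\le N$, with $\#S^{(i,j)}=i$, such that:
\begin{enumerate}
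\item The set $S^{(N,0)}$ has distribution \eqref{eq:ensemble}. Given this set, the sets on the bottom and right sides of the square are explicit functions of two independent uniform Gelfand-Tsetlin patterns with this top row.
\item Every other set is drawn from an explicit one-dimensional nearest neighbor Gibbs measure, which depends only on the sets to its south, southeast and east.
\item The function $h(i,j)=\#\{p\in S^{(i,j)}\colon p+i+j+N\text{ is odd}\}$ has distribution $\mathbb P_N$.
\end{enumerate}
\end{theorem}

Parity splits each set into two colors. Each color is a system of nonintersecting paths, and the colors interact when they share an edge. This is the two-color case of the vertex model for LLT polynomials \cite{LLT} found in \cite{CGKM}, \cite{ABW}. That model is usually taken with rows that are empty or full far away, and then its Cauchy identity has a scalar coefficient. It was used in this form to shuffle coupled domino tilings \cite{KN}. We work on the whole line, in the range of parameters where a row far to the left carries exactly one path. The color of that path is a spin, and two spins are exchanged by the six vertex $R$-matrix. The action of $U_q(\widehat{\mathfrak{sl}_2})$ on $q$-wedges \cite{KMS}, from which LLT polynomials arise, makes this plausible, but our proof is elementary. Domain wall boundary conditions freeze one color along the initial path, and the other color is then determinantal.

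\subsection{Outline}
Section~\ref{sec:YB} defines the row weights and checks their Yang-Baxter equation. Section~\ref{sec:cauchy} proves and bijectivises the skew Cauchy identity. Section~\ref{sec:field} constructs the field and proves Theorem~\ref{thm:intro}. Section~\ref{sec:time} proves Theorem~\ref{thm:main} for $\Delta<-1$, and Section~\ref{sec:other} treats $\Delta=-1$ and $\Delta>1$.

\section{Row weights and the Yang-Baxter equation}\label{sec:YB}

\subsection{Row weights}
Fix $\eta>0$ and put $\tau=e^{-\eta}$. A \emph{configuration of level} $k\in\Z$ is a finite set $S\subset\Z$ in which a point $p$ has \emph{color} $p+k \bmod 2$. Let $S_0$ and $S_1$ be its parts of colors $0$ and $1$, and write
\[
\hh(S)=\#S_1,\qquad |S|=\sum_{p\in S}p .
\]
For configurations $S$ and $S'$ of levels $k$ and $k+1$, a color $\gamma$, and $r\in\Z+\frac12$, put
\[
\nu_\gamma(r)=\#\{p\in S'_\gamma\colon p>r\}-\#\{p\in S_\gamma\colon p>r\}.
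\]

\begin{definition}\label{def:FG}
We define weights $F_{S'/S}(x)$ and $G_{S'/S}(x)$ for $x>0$. For $F$ we require $\#S'=\#S+1$ and set $(n_0,n_1)=(\nu_0,\nu_1)$. For $G$ we require $\#S'=\#S$ and set $(n_0,n_1)=(1+\nu_0,\nu_1)$. If $n_0$ and $n_1$ take only the values $0$ and $1$, the weight is
\[
x^{|S'|-|S|}\,\tau^{\sum_r n_0(r)n_1(r)} .
\]
In all other cases the weight is zero.
\end{definition}

Think of $S$ and $S'$ as the bottom and top of a row, with a horizontal arrow of color $\gamma$ at $r$ when $n_\gamma(r)=1$. Going from left to right, a point of $S$ starts a run of arrows of its color, and a point of $S'$ ends one. Far to the right, an $F$-row is empty and a $G$-row has one arrow, of color $0$. Far to the left, both rows have exactly one arrow. Its color is $\hh(S')-\hh(S)$, so this difference is $0$ or $1$ whenever the weight is nonzero. Since $\sum_r(\mathbf 1_{r<p}-\mathbf 1_{r<0})=p$, the nonzero weights are products of local factors:
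\begin{equation}\label{eq:local}
F_{S'/S}(x)=\prod_r x^{n_0(r)+n_1(r)-\mathbf 1_{r<0}}\,\tau^{n_0(r)n_1(r)},\qquad
G_{S'/S}(x)=\prod_r x^{n_0(r)+n_1(r)-1}\,\tau^{n_0(r)n_1(r)} .
\end{equation}
Up to a change of coordinates and of gauge, these are the two-color weights of \cite{CGKM} with $t=\tau^2$. We do not use this identification.

\subsection{Two rows}
Stack two rows, with configurations $S,M,T$ of levels $k,k+1,k+2$ from bottom to top. At each $r$, each color has a state in $\{00,10,01,11\}$, whose digits are its occupation numbers in the lower and the upper row. Let $\mathcal V$ be the space with this basis. Matrices act on row vectors from the right.

Let $E^+$ change the first digit from $0$ to $1$, and let $E^-$ change the second digit from $1$ to $0$. Each of them kills the remaining two states. They commute, so both commute with $J=E^+E^-$, which maps $01$ to $10$ and kills the other states. Put $H=1+J^{\mathsf T}$.

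Call the color of a site $p$ at levels $k$ and $k+2$ its \emph{outer} color, and call the other color \emph{inner}. When we pass $p$ from left to right, the state of the outer color is multiplied by
\[
E_p=(E^+)^{\mathbf 1_{p\in S}}(E^-)^{\mathbf 1_{p\in T}} .
\]
The state of the inner color is multiplied by $H$, whose two terms correspond to $p\notin M$ and $p\in M$. At the next site the two colors change roles. So, if the lower row has parameter $x$ and the upper row has parameter $y$, the transfer matrix on $\mathcal V\otimes\mathcal V$, with the outer color first, is
\[
\mathcal L_{x,y}(E_p)=(E_p\otimes H)\,D_{x,y}\,\Pi .
\]
Here $\Pi$ exchanges the two factors, and $D_{x,y}$ is diagonal with entry $x^{\epsilon_1+\epsilon_1'}y^{\epsilon_2+\epsilon_2'}\tau^{\epsilon_1\epsilon_1'+\epsilon_2\epsilon_2'}$ at the state $\epsilon_1\epsilon_2\otimes\epsilon_1'\epsilon_2'$. It carries the weight of the half-integer $p+\frac12$.

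\subsection{Yang-Baxter equation}
Put
\[
z=x/y,\qquad \omega=\tau/z,\qquad \beta=z^{-1}-z .
\]
Let $\rho(s)$ fix $00$ and $11$, and let it act by $\cell{s^{-1}}{0}{s^{-1}-s}{s}$ in the basis $(10,01)$. Define
\begin{equation}\label{eq:R}
\mathcal R=1\otimes\rho(z)+\beta\,J\otimes\rho(z/\tau).
\end{equation}
The next statement is a form of the Yang-Baxter equation of \cite[Section 4]{CGKM}. In these coordinates it has a short direct proof.

\begin{proposition}\label{prop:YB}
For $E\in\{1,E^+,E^-,E^+E^-\}$ we have $\mathcal L_{x,y}(E)\,\mathcal R=\mathcal R\,\mathcal L_{y,x}(E)$.
\end{proposition}

\begin{proof}
Since $\mathcal R$ commutes with $E\otimes1$, we may take $E=1$. With $\widetilde{\mathcal R}=\Pi\mathcal R\Pi$, the claim is
\begin{equation}\label{eq:YB1}
(1\otimes H)D_{x,y}\,\widetilde{\mathcal R}=\mathcal R\,(1\otimes H)D_{y,x}.
\end{equation}
All these matrices preserve the number of arrows of each color, so we check \eqref{eq:YB1} block by block. If neither color has exactly one arrow, then $\mathcal R=\widetilde{\mathcal R}=1$ and $D_{x,y}=D_{y,x}$.

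Suppose that just one of the colors has exactly one arrow. We cancel a common scalar and use the basis $(10,01)$ for that color. According to whether it is the inner or the outer color, \eqref{eq:YB1} reads
\[
\begin{pmatrix}z&1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\\beta&1\end{pmatrix}
=\begin{pmatrix}z^{-1}&0\\\beta&z\end{pmatrix}\begin{pmatrix}1&z\\0&z\end{pmatrix}
\quad\text{or}\quad
\begin{pmatrix}z&0\\0&1\end{pmatrix}\begin{pmatrix}z^{-1}&0\\\beta&z\end{pmatrix}
=\begin{pmatrix}1&0\\\beta&1\end{pmatrix}\begin{pmatrix}1&0\\0&z\end{pmatrix}.
\]
Both hold because $z+\beta=z^{-1}$.

In the last block, use the basis $e_1=10\otimes10$, $e_2=10\otimes01$, $e_3=01\otimes10$, $e_4=01\otimes01$. Then
\begin{equation}\label{eq:R4}
\mathcal R=\begin{pmatrix}z^{-1}&0&0&0\\\beta&z&0&0\\\beta\omega&0&z^{-1}&0\\\beta(\omega-\omega^{-1})&\beta\omega^{-1}&\beta&z\end{pmatrix},
\qquad
\frac{(1\otimes H)D_{x,y}}{xy}=\begin{pmatrix}\tau z&1&0&0\\0&1&0&0\\0&0&1&\omega\\0&0&0&\omega\end{pmatrix}.
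\end{equation}
The matrix $\widetilde{\mathcal R}$ is obtained from $\mathcal R$ by exchanging the indices $2$ and $3$. Replacing $D_{x,y}$ by $D_{y,x}$ exchanges $\tau z$ and $\omega$ in the second matrix. After division by $xy$, both sides of \eqref{eq:YB1} equal
\[
\begin{pmatrix}\omega z^{-1}&z^{-1}&0&0\\\beta\omega&z^{-1}&0&0\\\beta\omega^2&\beta\omega&z^{-1}&\tau\\\beta(\omega^2-1)&\beta\omega&\beta&\tau\end{pmatrix}.\qedhere
\]
\end{proof}

\section{Skew Cauchy identity and its bijectivisation}\label{sec:cauchy}

\subsection{The identity}
From now on $\tau<z<1$. Write $z=e^{-u}$, so that $0<u<\eta$, and define $a,b,c$ by \eqref{eq:param}.

\begin{theorem}[Skew Cauchy identity]\label{thm:cauchy}
Let $S$ and $T$ be configurations of levels $k$ and $k+2$ with $\#T=\#S+1$, and let $g\in\Z$. Then
\begin{equation}\label{eq:cauchy}
\sum_{M\colon\hh(M)=g}F_{M/S}(x)\,G_{T/M}(y)
=\frac1{2ab}\sum_{M'}w\cell{\hh(M')}{\hh(T)}{\hh(S)}{g}\,G_{M'/S}(y)\,F_{T/M'}(x),
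\end{equation}
where $M$ and $M'$ run over configurations of level $k+1$. Both sums converge.
\end{theorem}

\begin{proof}
\emph{A finite window.}
Fix $K_0>0$ with $S\cup T\subset[-K_0,K_0)$, and let $K>K_0$ be such that $K+k$ is even. Define the products, ordered from left to right,
\[
\mathsf U_K=x^{-K}y^{-2K}\prod_{p=-K}^{K-1}\mathcal L_{x,y}(E_p),\qquad
\mathsf V_K=x^{-K}y^{-2K}\prod_{p=-K}^{K-1}\mathcal L_{y,x}(E_p).
\]
Proposition~\ref{prop:YB} gives
\begin{equation}\label{eq:UV}
\mathsf U_K\mathcal R=\mathcal R\,\mathsf V_K .
\end{equation}
At both ends of the window the first tensor factor is color $0$. In this proof we always name states with color $0$ first.

Let $\xi_{\alpha\alpha'}$ be the state in which the lower row has a single arrow, of color $\alpha$, and the upper row has a single arrow, of color $\alpha'$. Thus
\[
\xi_{00}=11\otimes00,\qquad \xi_{11}=00\otimes11,\qquad \xi_{01}=e_2,\qquad \xi_{10}=e_3 .
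\]
Also put $\low=10\otimes00$ and $\up=01\otimes00$. For $\alpha,\alpha'\in\{0,1\}$ with $\alpha+\alpha'=\hh(T)-\hh(S)$, let
\[
U_{\alpha\alpha'}=\sum_{\hh(M)=\hh(S)+\alpha}F_{M/S}(x)G_{T/M}(y),\qquad
V_{\alpha\alpha'}=\sum_{\hh(M')=\hh(S)+\alpha}G_{M'/S}(y)F_{T/M'}(x).
\]
By \eqref{eq:local}, the entries $\mathsf U_K(\xi_{\alpha\alpha'},\up)$ and $\mathsf V_K(\xi_{\alpha\alpha'},\low)$ are the parts of these sums in which the middle configuration lies in $[-K,K)$. So they increase to $U_{\alpha\alpha'}$ and $V_{\alpha\alpha'}$.

\emph{The tails.}
Outside $[-K_0,K_0)$ the state can change only when the inner color passes from $10$ to $01$. Distribute the prefactor $x^{-K}y^{-2K}$ as $(xy)^{-1}$ on each negative half-integer and $y^{-1}$ on each positive one. The weights per half-integer are then as follows:
\[
\begin{array}{c|ccc|cc}
&\multicolumn{3}{c|}{\text{left of }-K_0}&\multicolumn{2}{c}{\text{right of }K_0}\\
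&e_1&\xi_{\alpha\alpha'}&e_4&\low&\up\\\hline
\mathsf U_K&\tau z&1&\omega&z&1\\
\mathsf V_K&\omega&1&\tau z&1&z
\end{array}
\]
The numbers $\tau z$, $\omega$ and $z$ are less than $1$. Starting from $\xi_{\alpha\alpha'}$, the state changes at most once in the left tail, to $e_4$. It changes at most once in the right tail, from $\low$ to $\up$. Hence $U_{\alpha\alpha'}$ and $V_{\alpha\alpha'}$ are finite, and $\mathsf U_K(\xi_{\alpha\alpha'},\low)=O(z^K)$.

If $\hh(T)-\hh(S)=1$ we also need $\mathsf V_K(e_1,\low)$. Here the state remains $e_1$ for $m\ge0$ sites, which contributes $\omega^m$. It then passes to $\xi_{01}$ if $m$ is even, and to $\xi_{10}$ if $m$ is odd. For fixed $m$, the remaining factor increases to $V_{01}$ or $V_{10}$ as $K\to\infty$. The terms in which the state remains $e_1$ throughout the left tail add up to $O(\omega^K)$. By dominated convergence,
\[
\lim_{K\to\infty}\mathsf V_K(e_1,\low)=\Lambda,\qquad\text{where}\quad \Lambda=\frac{V_{01}+\omega V_{10}}{1-\omega^2}.
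\]

\emph{The limit.}
Take the entry $(\xi_{\alpha\alpha'},\low)$ of \eqref{eq:UV}. By \eqref{eq:R}, its left side is
\[
\beta\,\mathsf U_K(\xi_{\alpha\alpha'},\up)+\mathsf U_K(\xi_{\alpha\alpha'},\low),
\]
which tends to $\beta U_{\alpha\alpha'}$. For the right side, $\mathcal R$ fixes $\xi_{00}$ and $\xi_{11}$, and its rows $e_2$, $e_3$ are given in \eqref{eq:R4}. We obtain
\[
\beta U_{\alpha\alpha}=V_{\alpha\alpha},\qquad
\beta U_{01}=zV_{01}+\beta\Lambda,\qquad
\beta U_{10}=z^{-1}V_{10}+\beta\omega\Lambda .
\]
Since $z=e^{-u}$ and $\omega=e^{u-\eta}$, we have
\[
\beta=2b,\qquad \frac{\omega}{1-\omega^2}=\frac1{2a},\qquad
\frac z\beta+\frac1{1-\omega^2}=\frac1{z\beta}+\frac{\omega^2}{1-\omega^2}=\frac c{2ab}.
\]
Therefore
\[
2ab\,U_{\alpha\alpha}=aV_{\alpha\alpha},\qquad
2ab\,U_{01}=cV_{01}+bV_{10},\qquad
2ab\,U_{10}=bV_{01}+cV_{10}.
\]
By \eqref{eq:w}, this is \eqref{eq:cauchy} with $\alpha=g-\hh(S)$ and $\alpha'=\hh(T)-g$. If these two numbers are not both in $\{0,1\}$, then both sides of \eqref{eq:cauchy} vanish.
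\end{proof}

\subsection{Transition probabilities}
\begin{definition}\label{def:step}
Let $F_{M/S}(x)G_{T/M}(y)>0$. The \emph{transition} $M\to M'$ draws $M'$ with probability proportional to the corresponding summand in the right side of \eqref{eq:cauchy}, where $g=\hh(M)$.
\end{definition}

This is a bijectivisation of \eqref{eq:cauchy} in the sense of \cite[Section 2]{BP}. It is of the type going back to \cite{DF} and \cite{BF}, in which the new term is drawn independently of the old one. The only information that it keeps about $M$ is the number $\hh(M)$.

\section{Yang-Baxter field}\label{sec:field}

In this section the weights may be inhomogeneous. Fix $x_1,\dots,x_N$ and $y_1,\dots,y_N$ with $\tau<x_i/y_j<1$ for all $i,j$. The cell $(i,j)$ has the weights \eqref{eq:param} with $e^{-u}=x_i/y_j$. We denote them by $a_{ij},b_{ij},c$, and write $w_{ij}(h)$ for the weight of this cell under $h$.

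\subsection{Processes along up-right paths}
The vertex $(i,j)$ will carry a configuration $S^{(i,j)}$ of level $i+j-N$ with $i$ points. Put $P_0=\varnothing$ and $P_j=\{1-j,3-j,\dots,j-1\}$. At level $j$, all points of $P_j$ have color $1$.

Let $\pi$ be an up-right lattice path from $(0,0)$ to $(N,N)$. Consider sequences $\mathbf S=(S^v)_{v\in\pi}$ with $S^{(0,0)}=\varnothing$ and $S^{(N,N)}=P_N$. The weight $W_\pi(\mathbf S)$ is the product of
\[
F_{S^{(i,j)}/S^{(i-1,j)}}(x_i)\ \text{ over horizontal edges of }\pi,\qquad
G_{S^{(i,j)}/S^{(i,j-1)}}(y_j)\ \text{ over vertical edges of }\pi .
\]
Let $\pi_0$ be the path along the bottom and right sides of the square, and let $\pi_1$ be the path along the left and top sides.

Write $A\prec A'$ if $\#A'=\#A+1$ and exactly one point of $A$ lies strictly between any two consecutive points of $A'$. A \emph{pattern} with top row $S\subset2\Z$ is a chain $\varnothing=A_0\prec A_1\prec\dots\prec A_N=S$ with $A_m\subset2\Z+N-m$. Write the $l$-th largest point of $A_m$ as $2\lambda^{(m)}_l+m+1-2l+C$, with one constant $C\equiv N+1\pmod 2$. This identifies patterns with ordinary Gelfand-Tsetlin patterns $(\lambda^{(m)})$.

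\begin{proposition}\label{prop:initial}
The sequences with $\hh(S^{(N,0)})=0$ and $W_{\pi_0}(\mathbf S)>0$ are exactly those of the form
\[
S^{(i,0)}=A_i,\qquad S^{(N,j)}=B_{N-j}\cup P_j,
\]
where $(A_m)$ and $(B_m)$ are patterns with the same top row $S$. For such a sequence,
\begin{equation}\label{eq:initial}
W_{\pi_0}(\mathbf S)=\prod_{p\in S}\tau^{p^-}\prod_{i=1}^Nx_i^{|A_i|-|A_{i-1}|}\prod_{j=1}^Ny_j^{|B_{N-j}|-|B_{N-j+1}|}.
\end{equation}
\end{proposition}

\begin{proof}
The count $\hh$ increases by $0$ or $1$ along each edge. So it vanishes on the bottom side and equals $j$ at $(N,j)$.

On the bottom side only color $0$ is present. There Definition~\ref{def:FG} says that $A_{i-1}\prec A_i$, and no power of $\tau$ appears.

On the right side, the condition on $n_1$ says that the color $1$ parts form an increasing chain for $\prec$. This chain ends with $P_N$. The only set $A$ with $A\prec P_j$ is $P_{j-1}$, so the chain is $(P_j)$, and $|P_j|=0$. The condition on $n_0$ says that the color $0$ parts satisfy $B_{N-j}\prec B_{N-j+1}$. This gives the description of the sequences and the powers of $x_i$ and $y_j$.

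It remains to find the power of $\tau$. In the row from $(N,j-1)$ to $(N,j)$, the arrows of color $1$ are at all $r<1-j$ and at $r=q+\frac12$ for $q\in P_{j-1}$. Let $g_j(p)$ be the number of these arrows to the right of $p$. In the same row,
\[
n_0(r)=\#\{p\in B_{N-j+1}\colon p<r\}-\#\{p\in B_{N-j}\colon p<r\}.
\]
Hence
\[
\sum_rn_0(r)n_1(r)=\sum_{p\in B_{N-j+1}}g_j(p)-\sum_{p\in B_{N-j}}g_j(p).
\]
A direct count shows that for $p\equiv j\pmod2$, in particular for $p\in B_{N-j}$,
\[
g_j(p)=g_{j+1}(p)=\max\bigl(0,\tfrac{j-p}2,-p\bigr).
\]
The sum over $j$ therefore telescopes to $\sum_{p\in S}g_1(p)=\sum_{p\in S}p^-$.
\end{proof}

\subsection{The field}
\begin{definition}\label{def:field}
Draw the configurations on $\pi_0$ with probability proportional to \eqref{eq:initial}. Then repeat the following step. Choose a cell $(i,j)$ whose corners
\[
S=S^{(i-1,j-1)},\qquad M=S^{(i,j-1)},\qquad T=S^{(i,j)}
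\]
are defined and whose fourth corner is not. Draw $S^{(i-1,j)}=M'$ by the transition of Definition~\ref{def:step} with parameters $x_i,y_j$. We call the result the \emph{two-color Yang-Baxter field}.
\end{definition}

Each cell uses its own independent randomness, so the order of the cells does not matter. The next theorem shows in particular that the weights \eqref{eq:initial} have a finite sum.

To state it, we define a measure $\mathcal M_\pi$ on pairs $(h,\mathbf S)$ for each up-right path $\pi$. Here $h$ is an integer function on the vertices lying on or southeast of $\pi$, with $h(i,0)=0$ and $h(N,j)=j$. The sequence $\mathbf S$ along $\pi$ must satisfy $\hh(S^v)=h(v)$ for all $v\in\pi$. The mass of such a pair is
\[
\mathcal M_\pi(h,\mathbf S)=W_\pi(\mathbf S)\prod_{\text{cells }(i,j)\text{ southeast of }\pi}\frac{w_{ij}(h)}{2a_{ij}b_{ij}} .
\]

\begin{theorem}\label{thm:field}
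For every $\pi$, the total mass of $\mathcal M_\pi$ is $Z_N/\prod_{i,j}2a_{ij}b_{ij}$. Under the field, put $h(v)=\hh(S^v)$. Then the heights on or southeast of $\pi$ and the configurations on $\pi$ have joint distribution proportional to $\mathcal M_\pi$. In particular, $h$ has distribution $\mathbb P_N$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:initial}, the measure $\mathcal M_{\pi_0}$ is given by \eqref{eq:initial}. Let $\pi$ pass through the southeast corner of the cell $(i,j)$ along two of its sides. Let $\pi'$ use the other two sides instead. Apply the transition at this cell to $\mathcal M_\pi$, and then forget $M$ while keeping its height $g=\hh(M)$.

Fix the heights on or southeast of $\pi$, and all configurations on $\pi$ except $M$. The only factor of $\mathcal M_\pi$ which depends on $M$ is $F_{M/S}(x_i)G_{T/M}(y_j)$. Its sum over $M$ with $\hh(M)=g$ is the left side of \eqref{eq:cauchy}. The transition divides this mass among the $M'$ in proportion to the summands on the right side of \eqref{eq:cauchy}. So, by Theorem~\ref{thm:cauchy}, each $M'$ receives exactly
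\[
\frac{w_{ij}(h)}{2a_{ij}b_{ij}}\,G_{M'/S}(y_j)F_{T/M'}(x_i),
\]
where $h$ is extended by $h(i-1,j)=\hh(M')$. Thus the step maps $\mathcal M_\pi$ to $\mathcal M_{\pi'}$. All masses are nonnegative, so this argument does not need the total mass to be finite. By induction, each $\mathcal M_\pi$ is the image of $\mathcal M_{\pi_0}$ under the steps of the field, and all these measures have the same total mass.

Now take $\pi=\pi_1$. On the left side all configurations are empty, and $G_{\varnothing/\varnothing}=1$. On the top side, $\hh$ has to increase from $0$ to $N$ in $N$ steps, so only color $1$ is present. As in Proposition~\ref{prop:initial}, this forces $S^{(i,N)}=P_i$, and each row has weight $1$. So exactly one sequence on $\pi_1$ has nonzero weight, its weight is $1$, and it imposes the remaining boundary conditions in \eqref{eq:DW}. Hence $\mathcal M_{\pi_1}$ gives mass $\prod_{i,j}w_{ij}(h)/(2a_{ij}b_{ij})$ to each domain wall height function. This proves all the claims.
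\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Take $x_i=e^{-u}$ and $y_j=1$. Then \eqref{eq:initial} equals $\prod_{p\in S}\mu(p)$ and does not depend on the two patterns. By the Weyl dimension formula, the number of patterns with top row $S$ is proportional to $\prod_{i<j}|p_i-p_j|$. This gives (1). Statement (2) is Definition~\ref{def:field} together with \eqref{eq:local}, and (3) is Theorem~\ref{thm:field}.
\end{proof}

\subsection{The Izergin-Korepin formula}
We have not used the determinant formula of \cite{Ize}, and it now follows.

\begin{corollary}\label{cor:IK}
If the $x_i$ are distinct and the $y_j$ are distinct, then
\[
Z_N=\frac{\prod_{i,j}2a_{ij}b_{ij}}{\prod_{i<j}(x_i/x_j-x_j/x_i)(y_j/y_i-y_i/y_j)}\,
\det\Bigl[\frac{c}{2a_{ij}b_{ij}}\Bigr]_{i,j=1}^N .
\]
\end{corollary}

\begin{proof}
Let $S=\{p_1>\dots>p_N\}$. The sum over the pattern $(A_m)$ in \eqref{eq:initial} is a Schur function of $x_1^2,\dots,x_N^2$ times a power of $x_1\cdots x_N$. It equals $\det[x_i^{p_l}]/\prod_{i<j}(x_i/x_j-x_j/x_i)$. The sum over $(B_m)$ is the same function of $y_1^{-1},\dots,y_N^{-1}$. Now sum over $S$ by the Cauchy-Binet formula, using
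\[
\sum_{p\in2\Z}z^p\tau^{p^-}=\frac1{1-z^2}+\frac{\omega^2}{1-\omega^2}=\frac c{2ab},
\]
and compare with the total mass in Theorem~\ref{thm:field}.
\end{proof}

\begin{remark}
The steps can be reversed. Given $h$, start from the frozen sequence on $\pi_1$. At each cell, draw $M$ with probability proportional to the summand on the left side of \eqref{eq:cauchy}, with $g=h(i,j-1)$. By the same computation this maps $\mathcal M_{\pi'}$ to $\mathcal M_\pi$. We get a randomized correspondence of RSK type, which turns a sample from $\mathbb P_N$ into two patterns with the distribution \eqref{eq:initial}.
\end{remark}

\section{Running time}\label{sec:time}

Return to homogeneous weights, and put
\[
\delta=\min(u,\eta-u,1),\qquad \mathsf W=\frac{N+\log(1/\delta)}{\delta}.
\]
The parameters $\tau$ and $z$ are computed once, from $\tau+\tau^{-1}=-2\Delta$ and $z^2=(a+b\tau)/(a+b/\tau)$. All implied constants in this section are absolute.

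\begin{theorem}\label{thm:time}
The two-color Yang-Baxter field can be sampled exactly with $O(N\mathsf W^2)$ operations in expectation.
\end{theorem}

For fixed weights $\mathsf W=O(N)$, so this gives Theorem~\ref{thm:main} for $\Delta<-1$. We treat the three stages of the construction in turn.

\subsection{The top row}
Let $S$ have distribution \eqref{eq:ensemble}, and put $W_0=\max(N,\max_{p\in S}|p|)$. The set $S$ is an orthogonal polynomial ensemble. With respect to $\mu$, it is determinantal with kernel
\[
\mathcal K(p,q)=\sum_{m=0}^{N-1}\frac{f_m(p)f_m(q)}{\|f_m\|^2},
\]
where the $f_m$ are the orthogonal polynomials of $\ell^2(2\Z,\mu)$.

\begin{lemma}\label{lem:width}
We have $\mathbb E\,W_0^2=O(\mathsf W^2)$.
\end{lemma}

\begin{proof}
The probability that $p\in S$ is $\mu(p)\sup_ff(p)^2/\|f\|^2$, where $f$ runs over nonzero polynomials of degree less than $N$. Let $p>0$, so that $\mu(p)=e^{-up}$. Put $\kappa=\lceil1/u\rceil$ and interpolate $f$ at the nodes $q_m=2\kappa m$, $0\le m<N$. The absolute values of the Lagrange polynomials at $p$ add up to at most
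\[
\sum_{m=0}^{N-1}\frac{(p/(2\kappa)+N)^{N-1}}{m!\,(N-1-m)!}=\frac{(p/\kappa+2N)^{N-1}}{(N-1)!}\le4^Ne^{up/4+N/2}.
\]
Here we used $X^n/n!\le4^ne^{X/4}$. Also $f(q_m)^2\le e^{uq_m}\|f\|^2\le e^{2(1+u)N}\|f\|^2$. Hence
\[
\mathrm{Prob}(p\in S)\le\exp\bigl((6+2u)N-up/2\bigr).
\]
For $p<0$ the same bound holds with $|p|$ and $\eta-u$ in place of $p$ and $u$. Consequently, for $|p|\ge16N/\delta$ this probability is at most $\exp(-\frac\delta2(|p|-16N/\delta))$. Summing over $p$, we get
\[
\mathrm{Prob}(W_0>16N/\delta+s)=O(\delta^{-1}e^{-\delta s/2}),\qquad s\ge0,
\]
and the lemma follows.
\end{proof}

The first $2N$ moments of $\mu$ come from the sums $\sigma_m=\sum_{n\ge0}n^mq^n$ with $q=z^2$ and $q=\omega^2$. These satisfy $(1-q)\sigma_m=q\sum_{l<m}\binom ml\sigma_l$ for $m\ge1$. The Gram-Schmidt procedure then gives all the $f_m$ in $O(N^3)$ operations.

We sample $S$ by the algorithm of \cite{HKPV} for projection kernels. When $n$ points remain to be chosen, it picks $p$ with probability $\mu(p)\mathcal K(p,p)/n$. It then replaces $\mathcal K$ by $\mathcal K-\mathcal K(\cdot,p)\mathcal K(p,\cdot)/\mathcal K(p,p)$. To pick $p$, draw a uniform number and scan the sites $0,2,-2,4,\dots$ until the accumulated probability exceeds it. Only sites with $|p|\le W_0$ are ever visited. For each visited site we store the values $f_m(p)$, the current diagonal value, and the values of the successive kernels at $p$ and the chosen points. This takes $O(N^2)$ operations per site in total. So this stage costs $O(N^2W_0)$.

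\subsection{The patterns}
Choose the constant $C$ so that the top row of the Gelfand-Tsetlin pattern is a partition $\lambda$ with $\lambda_N=0$. Then $\lambda_1\le W_0$. A uniform pattern is the same as a uniform semistandard tableau of shape $\lambda$ with entries at most $N$.

Krattenthaler's algorithm \cite[Section 4]{Kra} produces such a tableau exactly. It fills the boxes with independent uniform entries from explicit intervals, and performs one modified jeu de taquin slide for each box. There are at most $NW_0$ boxes, and each slide has at most $\lambda_1+N$ steps. So the two patterns cost $O(NW_0^2)$. All configurations on $\pi_0$ lie in $[-W_0,W_0]$.

\subsection{The transitions}
Attach to the cells independent variables $\Gamma_{ij}\in\{1,2,\dots\}$ with $\mathrm{Prob}(\Gamma_{ij}>n)=(\tau z)^{2n}$. Each can be generated by $\Gamma_{ij}$ coin tosses.

\begin{lemma}\label{lem:step}
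At the cell $(i,j)$, let $L=\min(S\cup T)$ and $L'=\max(S\cup T)$. The transition can be performed in $O(L'-L+\Gamma_{ij})$ operations, in such a way that $M'\subset[L-2\Gamma_{ij},L']$.
\end{lemma}

\begin{proof}
We use the description of the tails of $\mathsf V_K$ in the proof of Theorem~\ref{thm:cauchy}. The state far to the right is $\low$, and it cannot be reached from $\up$ at a site outside $S\cup T$. So $M'$ has no points to the right of $L'$.

To the left of $L$, the set $M'$ has at most one point, at which the state passes from $\xi_{01}$ or $\xi_{10}$ to $e_4$. Let this point be $L-d$. The parity of $d$ is determined by the state far to the left, that is, by $\hh(M')$. The weight depends on $d$ only through the factor $(\tau z)^d$.

Starting from $\low$, compute the partial products of the transfer matrices from $L'$ down to $L$. These matrices have bounded size, so this takes $O(L'-L+1)$ operations. There are at most two values of $\hh(M')$, and for each of them there may or may not be a point to the left of $L$. The total weights of these cases, including the factor $w$, are now explicit, and we choose one case. If there is a point to the left of $L$, take $d=2\Gamma_{ij}-1$ or $d=2\Gamma_{ij}$ according to the required parity. Finally, decide whether $p\in M'$ for $p=L,\dots,L'$ in this order. The conditional probabilities are ratios of the stored partial products.
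\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:time}]
Let $\mathcal G$ be the largest sum of the $\Gamma_{ij}$ along a path of cells from $(N,1)$ to $(1,N)$ with steps to the left and up. By Lemma~\ref{lem:step} and induction, all configurations of the field lie in $[-W_0-2\mathcal G,W_0]$. So the $N^2$ transitions cost $O(N^2(W_0+\mathcal G))$.

Since $\tau z\le e^{-\delta}$, we have $\mathbb E\,e^{\delta\Gamma_{ij}}\le1+e^\delta\le4$. There are at most $4^N$ paths, each with fewer than $2N$ cells. Thus $\mathbb E\,e^{\delta\mathcal G}\le4^{3N}$, and $\mathbb E\,\mathcal G=O(N/\delta)$ by Jensen's inequality. Adding the three stages and using Lemma~\ref{lem:width} and $N\le\mathsf W$, we obtain the claim.
\end{proof}

\section{Other values of $\Delta$}\label{sec:other}

\subsection{The line $\Delta=-1$}
Let $c=a+b$, and put $c'=c(1+N^{-2})$. Draw $h$ with the weights $(a,b,c')$, which are antiferroelectric. Accept it with probability $(c/c')^{n_c}$, where $n_c\le N^2$ is the number of cells of type $c$, and repeat until acceptance. The accepted sample has distribution $\mathbb P_N$ for the weights $(a,b,c)$. Each trial succeeds with probability at least $1/e$.

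For the weights $(a,b,c')$ we have
\[
\cosh\eta=1+\frac{c'^2-c^2}{2ab},\qquad \frac{\sinh u}{\sinh\eta}=\frac b{c'},\qquad \frac{\sinh(\eta-u)}{\sinh\eta}=\frac a{c'} .
\]
So $\delta$ is of order $1/N$, and $\mathsf W=O(N^2)$. Theorem~\ref{thm:time} and Wald's identity bound the expected cost by $O(N^5)$.

\subsection{The ferroelectric phase}
For $\Delta>1$ the original Yang-Baxter field is enough, once it is combined with a shift of the partitions. The shift is a probabilistic form of the refined Cauchy identity of \cite{War}, \cite{WZ}.

The reflection $h(i,j)\mapsto j-h(N-i,j)$ exchanges $a$ and $b$, so we may assume $b>a$. Define $t,\zeta\in(0,1)$ by
\[
\Delta=\frac{1+t}{2\sqrt t},\qquad \theta=\frac{1-\zeta}{1-t\zeta}=\frac a{b\sqrt t}.
\]
Here $\theta<1$, because $c^2=(b-a\sqrt t)(b-a/\sqrt t)>0$. Then $a:b:c=\sqrt t\,\theta:1:\sqrt{(1-\theta)(1-t\theta)}$.

Take the field $(\lambda^{(i,j)})_{0\le i,j\le N}$ of \cite[Definition 6.1]{BP} with $s=0$ and constant spectral parameters of ratio $\zeta$. The partition $\lambda^{(i,j)}$ has $j$ nonnegative parts, at most $i$ of which are nonzero. Let $m_k(\lambda)$ be the number of parts of $\lambda$ equal to $k$. We use three facts from \cite{BP}.
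\begin{enumerate}
\item Read the partitions from $(N,0)$ up to $(N,N)$ and then left to $(0,N)$, and call this interlacing sequence $\boldsymbol\lambda$. Its probability is proportional to $\zeta^{|\lambda^{(N,N)}|}$ times a product along the sequence, with a factor $1-t^m$ whenever some multiplicity $m_k$, $k\ge0$, increases from $m-1$ to $m$ \cite[Theorem 6.3]{BP}.
\item Given $\boldsymbol\lambda$, the rest of the field is obtained by the backward transitions. This follows by applying the reversibility relation \cite[Proposition 5.6]{BP} at each cell.
\item The function $h(i,j)=j-m_0(\lambda^{(i,j)})$ is the height function of a stochastic six vertex model \cite[Proposition 7.3 and Appendix A.1]{BP}. In the notation of \eqref{eq:w}, cells of type $b$ have weight $1$. The two cells of type $a$ have weights $\theta$ and $t\theta$, and the two cells of type $c$ have weights $1-\theta$ and $1-t\theta$.
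\end{enumerate}
The event $m_0(\lambda^{(N,N)})=0$ is the domain wall condition \eqref{eq:DW}. Under this condition the two cells of type $a$ occur equally often, and the counts of the two cells of type $c$ differ by $N$. So, conditionally on this event, $h$ has distribution $\mathbb P_N$. The event is exponentially unlikely, and the next lemma avoids waiting for it. Write $(t;t)_m=\prod_{l=1}^m(1-t^l)$.

\begin{lemma}\label{lem:shift}
Let $\boldsymbol\lambda^+$ be obtained from $\boldsymbol\lambda$ by adding $1$ to the first $\min(i,j)$ parts of each $\lambda^{(i,j)}$. This map is a bijection from all sequences in (1) onto those whose corner partition has no zero parts, and
\[
\mathrm{Prob}(\boldsymbol\lambda^+)=\zeta^N\,(t;t)_{m_0(\lambda^{(N,N)})}\,\mathrm{Prob}(\boldsymbol\lambda).
\]
\end{lemma}

\begin{proof}
Cut each $\lambda^{(i,j)}$ to its first $\min(i,j)$ parts. The sequence becomes a pair of Gelfand-Tsetlin patterns with nonnegative entries and common top row $\lambda^{(N,N)}$. The map adds $1$ to all entries of both patterns, so it is a bijection as claimed. It multiplies the power of $\zeta$ by $\zeta^N$.

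For $k\ge1$, the factors coming from $m_k$ in $\boldsymbol\lambda$ are those coming from $m_{k+1}$ in $\boldsymbol\lambda^+$. In every sequence $m_0$ rises from $0$ to $N$ in unit steps, and contributes $(t;t)_N$. It remains to consider $m_1$ in $\boldsymbol\lambda^+$, which is the number of zeros in the corresponding row of the original pattern. It rises from $0$ to $m_0(\lambda^{(N,N)})$ along the right side, and does not increase afterwards. So it contributes $(t;t)_{m_0(\lambda^{(N,N)})}$.
\end{proof}

The algorithm is as follows. Grow the field forward, and accept $\boldsymbol\lambda$ with probability $(t;t)_{m_0(\lambda^{(N,N)})}\ge(t;t)_\infty$. Repeat until acceptance. Replace $\boldsymbol\lambda$ by $\boldsymbol\lambda^+$, fill the square by backward transitions, and output $h$. By Lemma~\ref{lem:shift} and the three facts, the output has distribution $\mathbb P_N$.

A transition consists of one local move for each column up to the largest part involved. In a forward transition, the new largest part exceeds the largest parts of its neighbors by at most a geometric variable with ratio $\zeta$ \cite[proof of Lemma 5.2]{BP}. The argument used for $\mathcal G$ gives $\mathbb E\,\lambda^{(N,N)}_1=O(N)$. This bound survives conditioning on acceptance, and backward transitions only produce smaller parts. So the expected cost is $O(N^3)$, which completes the proof of Theorem~\ref{thm:main}.

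\begin{remark}\label{rmk:gap}
For $|\Delta|<1$ the number $\tau$ is not real, so the weights of Definition~\ref{def:FG} do not define probabilities. As $\Delta$ decreases to $1$, the bound $(t;t)_\infty$ tends to zero too quickly for the rejection argument used at $\Delta=-1$. We do not know how to extend Theorem~\ref{thm:main} to $-1<\Delta\le1$ by these methods.
\end{remark}

\end{document}
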